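\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bs}{\mathscr B}
\newcommand{\Ns}{\mathscr N}
\newcommand{\Fs}{\mathscr F}
\newcommand{\Rg}{\mathcal R}
\newcommand{\Zg}{\mathcal Z}
\newcommand{\Vg}{\mathcal V}
\newcommand{\Ug}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Completeness for time dependent $N$-body systems]
{Asymptotic completeness for $N$-body Schr\"odinger equations with large potentials of arbitrary time dependence}
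\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ quantum particles in $\R^d$ whose pair potentials are smooth and rapidly decreasing in space, but of arbitrary size and with arbitrary bounded dependence on time. For $d\ge3$ we prove that every solution splits into freely moving clusters of radius $O(t^{1/2+\ep})$, and that no probability is lost to infinite kinetic energy. For $d\geq5$ the internal states of each cluster form a finite dimensional space and have precompact orbits. This fails for $d=3,4$. The proof represents the phase space distribution of the solution by random paths of classical particles which merge and split.
\end{abstract}

\maketitle

\section{Introduction, Results}

Let $N\ge2$ particles of masses $m_1,\dots,m_N$ move in $\R^d$, $d\ge3$. We equip $X=\{x\in\R^{Nd}\colon\sum m_jx_j=0\}$ with the inner product $(x,x')=\sum m_jx_j\cdot x_j'$, put $p=-i\nabla_X$, $H_0=p^2/2$, and study
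\begin{equation}\label{SE}
i\partial_tu=(H_0+V(t,x))u,\qquad V(t,x)=\sum_{j<l}V_{jl}(t,x_j-x_l),
\end{equation}
in $L^2(X)$. The component $p_j$ is the velocity of the $j$-th particle. Throughout, the $V_{jl}$ are real, measurable, smooth in $y$, and
\begin{equation}\label{ass}
\sup_{t\in\R}|\partial_y^\alpha V_{jl}(t,y)|\le C_{\alpha n}\la y\ra^{-n}\quad\text{for all }\alpha,n .
\end{equation}
Nothing else is required of their size or of their dependence on $t$. The Dyson series defines a unitary propagator $U(t,s)$. Our aim is to determine the behavior of all solutions as $t\to\infty$.

For time independent short range potentials, asymptotic completeness is the theorem of Sigal and Soffer \cite{SS}; see also \cite{Gr,Yaf,De}. These proofs rest on the conservation of energy. For time dependent potentials, Yajima \cite{Ya24} showed that all particles become free, and that Sobolev norms stay bounded, when $d\ge3$ and the potentials are small. His potentials may be singular and complex. Neither conclusion survives for large potentials. Clusters can stay together, and Sobolev norms can be unbounded already for $N=2$ (Bourgain \cite{Bo}). For $N\ge3$ there is a further danger: clusters might exchange particles forever and gain energy at each exchange.

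Large potentials have mainly been studied in two settings. The first is $N=2$. There the solution is a free wave plus a weakly localized part, which is localized if $d\geq5$; see Soffer and Wu \cite{SW}, Liu and Soffer \cite{LS}, and the earlier nonlinear work of Tao \cite{Ta}. The second is periodic time dependence. Completeness is then known for $N=2$ \cite{Ya77} and, under strong additional conditions, for $N=3$ \cite{Na}. Building on \cite{MS}, Skibsted \cite{Sk} has recently shown for every $N$ that the channel wave operators span the scattering states of finite asymptotic energy. He leaves open whether other scattering states exist. We know of no completeness theorem for $N\ge3$ which allows large potentials with general time dependence.

For a nonempty $D\subset\{1,\dots,N\}$, let $x_D\in\R^d$ be the center of mass of $D$ and $p_D$ its velocity. For a partition $a$ into clusters, $x_a$ is obtained from $x$ by moving every particle to the center of its cluster, and $x^a=x-x_a$. This gives $X=X_a\oplus X^a$. We write $a'\le a$ if $a'$ is finer than $a$, and $a_{\max}$ for the partition with one cluster. Let $I_a$ be the sum of the potentials between different clusters. The propagator of $H_0+V-I_a$ is
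\[
U_a(t,s)=e^{-i(t-s)p_a^2/2}\otimes U^a(t,s).
\]
Since eigenfunctions are not available, we define the space of bound states by
\[
\Bs=\Big\{\psi\in L^2(X)\colon \lim_{t\to\infty}\|\one(|x|>\ep t)U(t,0)\psi\|=0\ \text{for all }\ep>0\Big\}.
\]
Each subsystem $D$ has such a space $\Bs^D$, with $\Bs^D=\mathbb C$ for one particle. We put $\Bs^a=\bigotimes_{D\in a}\Bs^D\subset L^2(X^a)$.

\begin{theorem}\label{th1}
Let $d\ge3$ and $N\ge2$, and assume \eqref{ass}.
\begin{enumerate}
\item For every $\psi\in L^2(X)$ there are unique $\psi_a\in L^2(X_a)\otimes\Bs^a$ such that
\[
\lim_{t\to\infty}\Big\|U(t,0)\psi-\sum_a\big(e^{-itp_a^2/2}\otimes U^a(t,0)\big)\psi_a\Big\|=0 .
\]
The map $\psi\mapsto(\psi_a)$ is unitary onto $\bigoplus_aL^2(X_a)\otimes\Bs^a$.
\item If $\psi\in\Bs$ and $\ep>0$, then $\|\one(|x|>t^{1/2+\ep})U(t,0)\psi\|\to0$ as $t\to\infty$.
\item For every $\psi\in L^2(X)$,
\[
\lim_{K\to\infty}\sup_{t\ge0}\|\one(|p|>K)U(t,0)\psi\|=0 .
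\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th2}
\begin{enumerate}
\item Let $d\ge5$ and $N\geq2$, and assume \eqref{ass}. For $\psi\in\Bs$ the orbit $\{U(t,0)\psi\colon t\ge0\}$ is precompact in $L^2(X)$, and
\begin{equation}\label{loc}
\limsup_{t\to\infty}\|\one(|x|>R)U(t,0)\psi\|\le CR^{-1/8}\|\psi\|,\qquad R>0 .
\end{equation}
Moreover $\dim\Bs\le C$. Here $C$ depends only on $d$, $N$, the masses and the constants in \eqref{ass}.
\item If $d=3$ or $4$, there are a two-body potential satisfying \eqref{ass} and a nonzero $\psi\in\Bs$ such that $U(t,0)\psi\to0$ weakly.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus for $d\ge5$ every system \eqref{SE} has a complete, finite set of channels with localized clusters. If $V$ is periodic in $t$, then $\Bs$ is invariant under the monodromy operator and contains its eigenvectors, so for $d\geq5$ it is their span. In particular, for $d\geq5$ a time independent Hamiltonian satisfying \eqref{ass} has finitely many eigenvalues, \emph{embedded ones included}. For finiteness results on the discrete spectrum see \cite{BBV} and its references. We do not treat singular or slowly decaying potentials.
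\end{remark}

In \S2 we collect two elementary lemmas. In \S3 we prove a propagation estimate in phase space which needs no bound on the energy. In \S4 we construct the wave operators and state Theorem \ref{th3}, which says that a state orthogonal to all their ranges has zero velocity along a sequence of times. This is the step which excludes endless acceleration. Admitting it, we prove Theorems \ref{th1} and \ref{th2} in \S5. In \S6 we show that, up to $O(h^{-\infty})$ and for times polynomial in a large parameter $h$, the phase space distributions of a solution are the marginals of a random classical path. Theorem \ref{th3} is proved in \S7. A path can gain speed only through a rapid break-up of an isolated subsystem. By induction on the size of that subsystem, such a break-up produces two groups of particles which never meet anything again, and this produces a component in the range of a wave operator.

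The cluster geometry and the convex functions of \S\S2--3 are modeled on \cite{Gr,Yaf,De}. The function $\Phi$ below is the weight of the interaction Morawetz inequality \cite{CKSTT}. The use of dispersion in a single relative coordinate goes back to Iorio and O'Carroll \cite{IO} and is also the basis of \cite{Ya24}. Wave packets with a freely evolving window were used in \cite{KKI}.

\section{Clusters and dispersion}

After rescaling we may assume $m_j\ge1$, so that $|x_j|\le|x|$. We also use the notation $x_a$ for configurations $x\in(\R^d)^D$ and partitions $a$ of a subset $D$. We fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi(z)=1$ for $|z|\le3$ and $\chi(z)=0$ for $|z|\ge4$, and put $\bar\chi=1-\chi$. We write $u(t)=U(t,0)\psi$. Let
\[
\Phi(x)=\sum_{j<l}m_jm_l|x_j-x_l| .
\]
Both $f=\Phi$ with $n=1$ and $f=|\cdot|^2$ with $n=2$ satisfy
\begin{equation}\label{jensen}
c|x_{a'}-x_a|^n\le f(x_{a'})-f(x_a)\le C|x_{a'}-x_a|^n,\qquad a'\le a .
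\end{equation}
For $\Phi$, apply Jensen's inequality to the pairs joining different clusters of $a$; the other pairs give the lower bound. Let $\Fs$ be the set of functions $\Phi+L$ on $X$ with $L$ linear and $\|L\|\le c_0$. We take $c_0>0$ so small that \eqref{jensen} holds with $n=1$ uniformly on $\Fs$. These functions are convex and comparable to $|x|$.

\begin{lemma}[cf.\ \cite{Gr}]\label{graf}
Let $\omega(a)=\sum_{D\in a}\Lambda^{|D|}$, where $\Lambda$ is a large constant. Let $f$ satisfy \eqref{jensen} and let $\kappa>0$. If $a$ maximizes $f(x_a)+\kappa^n\omega(a)$, then $|x^a|\le C\kappa$, and any two particles with $|x_j-x_l|\le\kappa$ lie in the same cluster of $a$.
\end{lemma}

\begin{proof}
Comparison with the partition in which $D\in a$ is broken into single particles gives $(\diam D)^n\le C\kappa^n\Lambda^{|D|}$. Suppose that $j\in D$, $l\in D'\neq D$ and $|D|\ge|D'|$. Joining $D$ and $D'$ lowers $f$ by at most $C_1\kappa^n\Lambda^{|D|}$, with $C_1$ independent of $\Lambda$. It raises $\kappa^n\omega$ by at least $\kappa^n\Lambda^{|D|}(\Lambda-2)$. This is impossible if $\Lambda>C_1+2$.
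\end{proof}

For disjoint nonempty sets $D_1,D_2$ we always write
\[
y=x_{D_1}-x_{D_2},\qquad v=p_{D_1}-p_{D_2},
\]
and $b$ for the partition into $D_1$, $D_2$ and the set of remaining particles, if any. We denote by $Y\subset X$ the $d$-dimensional space of vectors which are constant on $D_1$, constant on $D_2$, and zero elsewhere.

\begin{lemma}\label{disp}
Let $a\le b$, let $j,l$ lie in different clusters of $b$, and let $F\in L^2(\R^d)$. If $\ph$ is supported in $|y|\le R$ and $0<\nu\le\infty$, then
\[
\|F(x_j-x_l)U_a(t,s)\chi(v/\nu)\ph\|\le C\min\{\nu,R/|t-s|\}^{d/2}\|F\|_2\|\ph\| .
\]
\end{lemma}

\begin{proof}
Use coordinates $(y,z)$ on $Y\oplus Y^\perp$. Then $U_a$ is the tensor product of a free propagator in $y$ and a unitary operator in $z$. Also $x_j-x_l$ is a nonzero multiple of $y$ plus a linear function of $z$. It therefore suffices to bound the norm of $U_a\chi(v/\nu)\ph$ in $L^2_zL^\infty_y$. The operator in $z$ preserves the support in $y$, and $\chi(v/\nu)$ is uniformly bounded on $L^\infty_y$. So Bernstein's inequality and the free $L^1$--$L^\infty$ estimate give the two bounds.
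\end{proof}

\section{Phase space scheme}

For $g\in L^2(X)$ define $W_g\colon L^2(X)\to L^2(X\times X)$ by
\[
W_g\ph(x,p)=(2\pi)^{-\dim X/2}\int e^{-i(p,x')}\overline{g(x'-x)}\ph(x')dx' .
\]
Then $\|W_g\ph\|=\|g\|\|\ph\|$. For even $g$ the marginals of the measure $|W_g\ph|^2dxdp$ are $|\ph|^2*|g|^2$ and $|\hat\ph|^2*|\hat g|^2$. We fix a real even $g$ with $\|g\|=1$ and $\hat g\in C_0^\infty(\{|p|<1\})$. Let $g_\sigma$ be the normalized multiple of $g(\cdot/\sigma)$.

A \emph{kick} of the pair $(j,l)$ is a translation $p_j\mapsto p_j+\xi/m_j$, $p_l\mapsto p_l-\xi/m_l$. By the Fourier inversion formula,
\begin{equation}\label{kick}
W_gV_{jl}(t)=\Vg_{jl}(t)W_g
\end{equation}
for every window, where the selfadjoint operator $\Vg_{jl}(t)$ is the integral of these kicks against $\hat V_{jl}(t,\xi)$. The formula for the position marginal and \eqref{ass} give, for any normalized window $g'$,
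\begin{equation}\label{tail}
\|\one(|x_j-x_l|>w)W_{g'}V_{jl}(t)\|\le C_nw^{-n}+C\|\one(|x|>w/4)g'\| .
\end{equation}

In the rest of this section $t_0\ge0$, and $R,\sigma,\nu$ satisfy
\begin{equation}\label{par}
1\le\sigma\le R^{1-\ep},\qquad \sigma\nu\ge C_0 ,
\end{equation}
for a fixed $\ep>0$ and a large constant $C_0$. Let $W_t$ be the transform with window $g(t)=e^{-i(t-t_0)H_0}g_\sigma$. Put $\mu_t=|W_tu(t)|^2dxdp$ and $w(t)=R+\nu|t-t_0|$. By nonstationary phase,
\begin{equation}\label{window}
\|\one(|x|>cw(t))g(t)\|\le C_n(\sigma/w(t))^n\qquad\text{if }c\ge2/C_0 .
\end{equation}
For $f\in\Fs$ define
\[
\Gamma(t,x)=\max_a\{f(x_a)+w(t)\omega(a)\}.
\]
For $\pm(t-t_0)\ge0$ the function $s\mapsto\Gamma(t\pm s,x\pm sp)$ is convex on $[0,\infty)$. Its right derivative at $0$ is
\begin{equation}\label{der}
\partial^\pm\Gamma=\max\{\pm\lambda_a+\nu\omega(a)\},\qquad\lambda_a=\frac d{ds}f(x_a+sp_a)\Big|_{s=0},
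\end{equation}
where $a$ runs over the maximizers at $(t,x)$. The derivative $\lambda_a$ exists because the clusters of a maximizer have distinct centers. For $\alpha\in\R$ and $\beta\ge-\infty$ let
\[
Z_t^\pm=\{(x,p)\colon\partial^\pm\Gamma>\alpha,\ \Gamma(t,x)\ge\beta+\alpha|t-t_0|\}.
\]

\begin{lemma}\label{escape}
Uniformly in $t_0,\alpha,\beta$ and in $t$ with $\pm(t-t_0)\ge0$,
\[
\mu_{t_0}(Z^\pm_{t_0})\le\mu_t(Z_t^\pm)+O(R^{-\infty})\|\psi\|^2 .
\]
\end{lemma}

\begin{proof}
We treat the sign $+$; the other is symmetric. Put $F(t)=W_{t_0}e^{i(t-t_0)H_0}u(t)$. Up to a phase, this is $W_tu(t)$ composed with the free flow, and it is absolutely continuous in $t$. By convexity, the pullbacks of $Z^+_t$ under the free flow increase with $t$. Integrating $\partial_t|F|^2$ from the time at which a point enters these sets, we get
\[
\mu_t(Z^+_t)-\mu_{t_0}(Z^+_{t_0})\ge-2\sum_{j<l}\int_{t_0}^t|\operatorname{Im}\la\one_{Z^+_s}W_su(s),W_sV_{jl}(s)u(s)\ra|\,ds .
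\]
Where $|x_j-x_l|\le w(s)$, all maximizers join $j$ and $l$. By \eqref{der}, this part of $Z_s^+$ is invariant under kicks of $(j,l)$. Its indicator commutes with $\Vg_{jl}$, so it contributes a real number by \eqref{kick}. The remaining part is $O(R^{-\infty})\|\psi\|^2$ after integration, by \eqref{tail} and \eqref{window}.
\end{proof}

Let $\Fs_0$ be a sufficiently fine finite net in $\Fs$. Let $\Zg^\pm$ be the union over $f\in\Fs_0$ of the sets $Z_{t_0}^\pm$ with $\alpha=2\nu\omega(a_{\max})$ and $\beta=-\infty$. These sets do not depend on $t_0$.

\begin{lemma}\label{inout}
\begin{enumerate}
\item If $(x,p)\notin\Zg^+\cup\Zg^-$, there is a partition $a$ with $|x^a|\le CR$ and $|p_a|\le C\nu$.
\item For every $\psi$,
\[
\mu_{t_0}(\Zg^-)\le C\min\{\|\one(|x|\ge c(R+\nu t_0))\psi\|^2,\|\one(|p|\ge c\nu)\psi\|^2\}+O(R^{-\infty})\|\psi\|^2.
\]
\item We have $\mu_{t_0}(\Zg^+)=O(R^{-\infty})\|\psi\|^2$ if there are $T_n\to\infty$ such that
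\begin{equation}\label{slow}
\|\one(|x|>\delta T_n)u(T_n)\|\to0\quad\text{for all }\delta>0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $f=\Phi+L$, the number $\lambda_a$ is $L(p_a)$ plus a term independent of $L$. So the set of $L$ with $|\lambda_a|<c|p_a|$ lies in a slab of width $2c$. For small $c$, some element of $\Fs_0$ avoids these slabs for all $a$ with distinct centers. A maximizer $a$ for this element has $c|p_a|\le|\lambda_a|\le\alpha$, and $|x^a|\le CR$ by Lemma \ref{graf}.

(2), (3) On $Z_t^\pm$ some maximizer has $|\lambda_a|>\nu\omega(a_{\max})$. Hence $|p|\ge c\nu$ and $a\neq a_{\max}$, and the latter implies $|x|\ge w(t)/2$. Now apply Lemma \ref{escape} with $t=0$ or $t=T_n$, and use the formulas for the marginals and \eqref{window}.
\end{proof}

\section{Wave operators}

\begin{lemma}
For every $a$, the strong limit $\Omega_a=\lim_{t\to\infty}U(0,t)U_a(t,0)$ exists on $L^2(X)$.
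\end{lemma}

\begin{proof}
Let $V_{jl}$ be a term of $I_a$. Apply Lemma \ref{disp} with $\nu=\infty$, where $D_1$ is the cluster of $a$ containing $j$ and $D_2$ is its complement. For compactly supported $\ph$ we obtain $\|I_aU_a(t,0)\ph\|\le Ct^{-d/2}$, which is integrable at infinity.
\end{proof}

Let $\Ns$ be the space of vectors orthogonal to the ranges of all $\Omega_a$ with $a\ne a_{\max}$. For $\psi\in\Ns$ we have $\la U_b(t',t)\ph,u(t')\ra\to0$ as $t'\to\infty$. Therefore
\begin{equation}\label{cook}
|\la\ph,u(t)\ra|\le\|\psi\|\int_t^\infty\|I_b(t')U_b(t',t)\ph\|dt',\qquad\ph\in L^2(X).
\end{equation}

\begin{theorem}\label{th3}
Let $d\ge3$. Every $\psi\in\Ns$ satisfies \eqref{slow} for some sequence $T_n\to\infty$.
\end{theorem}

The proof occupies \S\S6--7. We first draw the consequences.

\section{Proof of Theorems \ref{th1} and \ref{th2}}

\subsection*{Proof of Theorem \ref{th1} (2)}
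Let $\psi\in\Ns$. Take $R=t_0^{1/2+\ep}$, $\nu=R/t_0$ and $\sigma=t_0^{1/2}$, and fix $f\in\Fs_0$. By Theorem \ref{th3} and Lemma \ref{inout} (3), $\mu_{t_0}(\Zg^+)\to0$ as $t_0\to\infty$. By \eqref{der}, a point outside $\Zg^+$ with $|x|\ge C_1R$ belongs to the set $Z_{t_0}^-$ with $\alpha=-3\nu\omega(a_{\max})$ and $\beta=cC_1R$. If $C_1$ is large, the corresponding set $Z_0^-$ lies in $\{|x|\ge R\}$. Its $\mu_0$-measure tends to zero. Lemma \ref{escape} gives $\mu_{t_0}(|x|\ge C_1R)\to0$.

Since $\ep$ is arbitrary, this proves (2) for $\psi\in\Ns$. In particular $\Ns\subset\Bs$. Conversely, if $a\ne a_{\max}$, the distribution of $x_a/t$ in the state $U_a(t,0)\ph$ has an absolutely continuous limit. So $\Bs\subset\Ns$, and $\Bs=\Ns$.\qed

\subsection*{Proof of Theorem \ref{th1} (1)}
We have to show that the closed spaces $\Omega_a(L^2(X_a)\otimes\Bs^a)$ are mutually orthogonal and span $L^2(X)$. For a solution starting in the $a$-th space, $(x_j-x_l)/t$ tends to zero in probability if $a$ joins $j$ and $l$. Otherwise it has an absolutely continuous limit distribution. This gives the orthogonality.

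Since $\Ns=\Bs$, the space $\Bs$ and the ranges of the $\Omega_a$, $a\ne a_{\max}$, span $L^2(X)$. By induction on $N$, statement (1) holds for every cluster of such an $a$. Hence each $U_a(t,0)\ph$ is asymptotic to a sum $\sum_{a'\le a}U_{a'}(t,0)\psi_{a'}$ with $\psi_{a'}\in L^2(X_{a'})\otimes\Bs^{a'}$. Thus $\Omega_a\ph=\sum\Omega_{a'}\psi_{a'}$.\qed

\subsection*{Proof of Theorem \ref{th1} (3)}
By (1), the density of finite sums of tensor products and the continuity in $t$, it suffices to treat a normalized $\psi\in\Bs$. Take $R=K^{1/2}$, $\nu=K$, $\sigma=1$ and $\delta=K^{-1/4}$. Write $\mu^t=|W_gu(t)|^2dxdp$. Lemma \ref{inout} (2), (3) show that $\sup_{t\geq0}\mu^t(\Zg^+\cup\Zg^-)\to0$ as $K\to\infty$.

Let $|p|\ge C_1K$ with $C_1$ large. If $(x+sp,p)\notin\Zg^+\cup\Zg^-$, then Lemma \ref{inout} (1) yields an $a$ with $|p^a|\ge K$ and $|x^a+sp^a|\le CK^{1/2}$. The set of such $s$ has measure at most $CK^{-1/2}\le\delta/2$. For $0\le s\le\delta$, the measure $\mu^{t+s}$ differs from the free transport of $\mu^t$ by $O(\delta)$ in total variation, because $V$ is bounded and $\|e^{-isH_0}g-g\|\le Cs$. Consequently
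\[
\mu^t(|p|\ge C_1K)\le\frac2\delta\int_0^\delta\mu^{t+s}(\Zg^+\cup\Zg^-)ds+C\delta .
\]
The right side tends to zero uniformly in $t$.\qed

\subsection*{Proof of Theorem \ref{th2} (1)}
For $R=2^n\ge R_0$, with $R_0$ large, take $\nu=R^{-3/4}$, $\sigma=R^{7/8}$ and $t_0=t$. Write $\mu_R$ and $\Zg_R^\pm$ for the resulting $\mu_{t_0}$ and $\Zg^\pm$. Let $A_R=\{C_1R\le|x|\le8C_1R\}$ with $C_1$ large. The formula for the position marginal gives, for all $\psi$,
\begin{equation}\label{shell}
\tfrac12\|\one(|x|\ge4C_1R_0)u(t)\|^2\le\sum_R\mu_R(A_R)\le C\|\psi\|^2 .
\end{equation}

We first consider $\Zg_R^-$. We have $\inf_R(R+R^{-3/4}t)\to\infty$ as $t\to\infty$. So for compactly supported $\psi$, Lemma \ref{inout} (2) gives
\[
\limsup_{t\to\infty}\sum_R\mu_R(A_R\cap\Zg_R^-)\le CR_0^{-1}\|\psi\|^2 .
\]
The sum is the square of a seminorm of $\psi$, bounded uniformly in $t$ by \eqref{shell}. Hence the estimate extends to all $\psi$.

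Now let $\psi\in\Bs$ with $\|\psi\|=1$. Then $\mu_R(\Zg_R^+)=O(R^{-\infty})$. At the remaining points of $A_R$, the partition of Lemma \ref{inout} (1) is not $a_{\max}$. So $|v|\le C\nu$ for some complementary sets $D_1,D_2$. For a large constant $C_2$,
\[
\mu_R(A_R\cap\{|v|\le C\nu\})^{1/2}\le\|\one(|y|\le C_2R)\chi(v/C_2\nu)u(t)\|+O(R^{-\infty}).
\]
By \eqref{cook} and Lemma \ref{disp}, the norm on the right is at most
\[
C\int_0^\infty\min\{\nu,R/s\}^{d/2}ds\le CR\nu^{d/2-1}\le CR^{-1/8}.
\]
The last step uses $d\ge5$. Summation over $R$ proves \eqref{loc}.

Consider
\[
Q=\frac1\delta\int_0^\delta e^{isH_0}\one(|x|\le R)e^{-isH_0}ds,\qquad0\le Q\le1 .
\]
The operator $\one(|x|\le R)e^{isH_0}\one(|x|\le R)$ is Hilbert--Schmidt for $s\ne0$. Hence $Q^2$, and so $Q$, is compact. By \eqref{loc} and the boundedness of $V$,
\[
\limsup_{t\to\infty}\la u(t),(1-Q)u(t)\ra\le C(R^{-1/4}+\delta)\|\psi\|^2,\qquad\psi\in\Bs .
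\]
As $(1-Q)^2\le1-Q$, the orbit is precompact. The estimate is uniform on the unit sphere of any finite dimensional subspace of $\Bs$. Choose $R,\delta$ with $C(R^{-1/4}+\delta)<1/2$. By the min-max principle, $\dim\Bs$ is at most the number of eigenvalues of $Q$ in $[1/2,1]$.\qed

\subsection*{Proof of Theorem \ref{th2} (2)}
Identify $X$ with $\R^d$. For $0<\lambda\le1$ let $G_\lambda$ be the Green function of $-\Delta+\lambda^2$. Put
\[
\phi_\lambda=\chi+\bar\chi G_\lambda>0,\qquad V_\lambda=\tfrac12(\Delta\phi_\lambda/\phi_\lambda-\lambda^2).
\]
The $V_\lambda$ are supported in $|x|\le4$. They are bounded in $C^\infty$, since $G_\lambda\to c|x|^{2-d}$ smoothly away from the origin as $\lambda\to0$. The vector $e_\lambda=\phi_\lambda/\|\phi_\lambda\|$ is the ground state of $H_0+V_\lambda$, with the simple isolated eigenvalue $-\lambda^2/2$.

Let $\lambda(t)$ decrease smoothly from $1/n$ to $1/(n+1)$ on $[t_n,t_{n+1}]$. By the adiabatic theorem \cite{Ka}, we can choose $t_n\ge n^2$ so sparse that on this interval $U(t,t_n)e_{1/n}$ is within $2^{-n}$ of $e_{\lambda(t)}$, up to a phase. After adjusting phases, $U(0,t_n)e_{1/n}$ converges to a unit vector $\psi$, and the distance from $u(t)$ to $\mathbb Ce_{\lambda(t)}$ tends to zero. Since $t\lambda(t)\to\infty$, we have $\psi\in\Bs$. For $d\le4$ we have $\|\phi_\lambda\|\to\infty$, so $e_\lambda\to0$ weakly.\qed

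\section{Classical paths}

From now on $\|\psi\|=1$ and $h$ is a large integer. We put
\[
\sigma=h^4,\qquad\Delta=h^8,\qquad J=h^{12},\qquad\eta=h^{-1},
\]
so that $\Delta$ now denotes a time step. We use the \emph{fixed} window $g_\sigma$, and write $W=W^{(h)}=W_{g_\sigma}$ and $\mu_t=|Wu(t)|^2dxdp$. A quantity is \emph{negligible} if it is $O(h^{-\infty})$. The letter $M$ denotes an arbitrary fixed exponent, and statements hold for $h$ large depending on $M$. A set $D$ of particles is \emph{$r$-isolated} if $|x_j-x_l|>r$ whenever $j\in D$ and $l\notin D$.

\begin{definition}
The closed relation $\Rg$ on $X\times X$ consists of the steps $(x,p)\to(x',p')$ such that
\[
|p'-p|\le J,\qquad|x'-x-\Delta p|\le\Delta J,
\]
and such that every $D$ which is $4\Delta(|p|+J)$-isolated at $x$ satisfies
\begin{equation}\label{free}
p'_D=p_D,\qquad|x'_D-x_D-\Delta p_D|\le\eta\Delta .
\end{equation}
A \emph{chain} is a sequence of such steps, indexed by times with spacing $\Delta$.
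\end{definition}

It is essential that $p_D$ is conserved exactly in \eqref{free}.

\begin{lemma}\label{step}
The following hold uniformly in $t$ and in the Borel sets $Z,Z'$.
\begin{enumerate}
\item If $\Rg(Z)\subset Z'$, then for every partition $a$ and every $\ph$,
\[
\|\one_ZW\ph\|\le\|\one_{Z'}WU_a(t+\Delta,t)\ph\|+O(h^{-\infty})\|\ph\| .
\]
\item If the clusters of $a$ are $4\Delta(|p|+J)$-isolated on $Z$, then the operator $(U-U_a)(t+\Delta,t)W^*\one_Z$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) it suffices to treat $U$, since $U_a$ is a special case. Integration by parts gives
\[
WH_0=\big(p^2/2+(p,D_x)+D_x^2/2\big)W,\qquad D_x=-i\nabla_x .
\]
On the range of $W$ we have $|D_x|\le1/\sigma$. There $D_x^2/2$ agrees with $\sigma^{-2}\theta(\sigma D_x)$ for a real even Schwartz function $\theta$. Let $K$ be this convolution operator with its kernel cut off at $|x|=h^5$. Then $\|K\|\le C/\Delta$. Let $\Vg_{jl}'$ be $\Vg_{jl}$ with the kicks restricted to $|\xi|\le h$, and let $\Ug$ be the unitary propagator from $t$ to $t+\Delta$ of
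\[
p^2/2+(p,D_x)+K+\sum_{j<l}\one(|x_j-x_l|\le h^5)\Vg'_{jl}(\cdot).
\]
By \eqref{ass}, \eqref{kick}, \eqref{tail} and Duhamel's formula, $\Ug W-WU(t+\Delta,t)$ is negligible.

Expand $\Ug$ in a Dyson series in $K$, and keep the terms of order at most $h$. Each of them contains at most $h+1$ unitary propagators without $K$. Expand these in the $\Vg'_{jl}$, and keep the orders up to $h\Delta$. Both truncations have negligible errors.

The resulting operator $\Ug'$ is an integral of products of multiplication operators, free transports, at most $h$ translations of $x$ of size $\le h^5$, and at most $2h^{10}$ kicks of size $\le Ch$. A pair is kicked only while its distance is at most $h^5$. So $p$ changes by at most $Ch^{11}$, and a set which is $4\Delta(|p|+J)$-isolated at the start exchanges no kick with its complement. Each product therefore moves points according to $\Rg$, and $\one_{Z'}\Ug'\one_Z=\Ug'\one_Z$. Statement (1) now follows from $\|\one_ZW\ph\|^2=\la\Ug\one_ZW\ph,\Ug W\ph\ra$.

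Under the hypothesis of (2), no kick between clusters of $a$ contributes to $\Ug'\one_Z$. This operator is thus the same for $U$ and $U_a$. Since $W^*\Ug-U(t+\Delta,t)W^*$ is negligible, (2) follows.
\end{proof}

We use Strassen's theorem \cite[Theorem 11]{St}. It states that if $\mu,\mu'$ are probability measures on a Polish space, $\Rg$ is a closed relation, and $\mu(Z)\le\mu'(\Rg(Z))+\ep$ for all open $Z$, then some coupling of $\mu$ and $\mu'$ gives $\Rg$ mass at least $1-\ep$. Lemma \ref{step} (1) provides such a coupling for each time step. Joining them into a Markov process, we obtain:

\begin{corollary}\label{process}
For $s\ge0$ there is a random sequence $z(t)$, $t\in(s+\Delta\Z)\cap[s,s+h^M]$, such that $z(t)$ has law $\mu_t$ and $z$ is a chain outside an event of negligible probability.
\end{corollary}

\begin{definition}
Let $k\ge h^{13}$. A \emph{$k$-path} of a set $D$ is a sequence $z(t)=(x_j(t),p_j(t))_{j\in D}$, with time step $\Delta$, with two properties. In one step each $x_j-x_l$ changes by at most $4k\Delta$. In each step, \eqref{free} holds for every subset which is $8k\Delta$-isolated within $D$, including $D$ itself.
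\end{definition}

A chain with $|p|\le k$ is a $k$-path. The restriction of a $k$-path to a subset which stays $8k\Delta$-isolated is again a $k$-path. We next show that the velocities along a path have essentially bounded variation.

\begin{lemma}\label{BV}
Consider a $k$-path in $X\times X$ on an interval $[s,s']$ of length at most $h^M$. Let $\ell$ be a positive multiple of $\Delta$, and let $C_M(\eta\log h+k\Delta/\ell)\le\nu\le k$. Then the sequence
\[
\xi_n=\ell^{-1}\big(x(s+(n+1)\ell)-x(s+n\ell)\big)
\]
can be cut into at most $Ck/\nu$ consecutive blocks, each of diameter at most $\nu$.
\end{lemma}

\begin{proof}
Let $f\in\Fs$ and $t_1<t_2$. Let $A$ be the affine function which agrees with $f(x(t))$ at $t_1$ and $t_2$. We claim that
\begin{equation}\label{three}
H:=\max_{t_1\le t\le t_2}\{f(x(t))-A(t)\}\le C\ep,\qquad\ep=\eta(t_2-t_1)+k\Delta .
\end{equation}
Suppose that $f(x_a(t))-A(t)\ge H-\delta$ for some $a$ and $t$. This holds with $\delta=0$ for the finest partition at a maximum point. Take the largest subinterval of $[t_1,t_2]$ containing $t$ in whose steps all clusters of $a$ are $8k\Delta$-isolated. On it $x_a$ is affine up to $C\ep$. Since $f$ is convex, one of its end points $t'$ satisfies
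\[
f(x_a(t'))-A(t')\ge H-\delta-C\ep .
\]
If $t'\in\{t_1,t_2\}$, then $H\le\delta+C\ep$ by \eqref{jensen}. Otherwise two clusters are within $Ck\Delta$ of each other at time $t'$. Moreover $|x^a(t')|\le C(\delta+\ep)$, by \eqref{jensen} and the definition of $H$. Joining these two clusters reproduces our supposition with a coarser partition and with $C(\delta+\ep)$ in place of $\delta$. This can happen at most $N-1$ times, and \eqref{three} follows.

By \eqref{three}, the slope of $f(x(t))$ over an interval of length $\ell'$ exceeds the slope over an interval with the same left end and length in $[\ell',2\ell']$ by at most $C(\eta+k\Delta/\ell')$. The reverse comparison holds for a common right end. Repeated doubling shows that, for $n<n'$, the slope over the $n$-th interval of length $\ell$ exceeds that over the $n'$-th by at most $C(M\eta\log h+k\Delta/\ell)$.

Let $\phi_n=O(k)$ be these slopes for $f=\Phi$. Letting $f$ range over $\Fs$, we get
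\[
|\xi_{n'}-\xi_n|\le C(\phi_{n'}-\phi_n)+\nu/4,\qquad n<n' .
\]
Start a new block whenever $\xi_n$ differs from the first term of the current block by more than $\nu/2$. From one start to the next, $\phi_n$ increases by at least $c\nu$.
\end{proof}

For $L\ge h^{40}$, let $\Sigma(h,L)$ be the set of $(x,p)$ with $|p|\le h^{14}$ for which there are disjoint nonempty $h^{40}$-isolated sets $D_1,D_2$ with $|y|\le L$ and $|v|\ge h^{-1/2}$.

\begin{lemma}\label{chain}
Consider a chain of duration at most $h^M$.
\begin{enumerate}
\item If $h^{13}\le K\le h^{15}$ and $|p(s)|\le K$, then $|p(t)|\le2K$ for all $t\ge s$.
\item The chain spends at most a time $Ch^{15}L$ in $\Sigma(h,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Stop the chain when $|p|$ first exceeds $3K/2$. Apply Lemma \ref{BV} with $k=2K$, $\nu=\theta k$ and $\ell$ of order $\Delta/\theta$, where $\theta$ is a small constant. During a block, $p$ stays within $2\nu$ of a constant vector $\xi$, because $J\ell/\Delta\ll\nu$.

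Let $a$ consist of the connected components of the graph $|\xi_j-\xi_l|\le10\nu$. Then $|p^a|\le C\nu$. Two particles from different components have relative speed at least $5\nu$ in a fixed direction. They are within $8k\Delta$ of each other during at most $C/\theta$ steps. Only such steps change $p_a$. Hence $|p|^2$ changes by at most $C(\nu^2+kJ/\theta)$ in a block, and by at most $C(\theta k^2+kJ/\theta^2)$ altogether. This is less than $K^2$ for small $\theta$ and large $h$. So the chain is never stopped.

(2) After its first visit to $\Sigma(h,L)$ the chain is a $k$-path with $k=2h^{14}$. Apply Lemma \ref{BV} with $\ell=h^{23}$ and $\nu=ch^{-1/2}$. Suppose that a visit with the sets $D_1,D_2$ occurs in one of the intervals of length $\ell$. Since $k\ell\ll h^{40}$, these sets are isolated throughout that interval, and the difference quotient of $y$ has size at least $h^{-1/2}/2$. In the whole block, the difference quotients of $y$ then have a component $\ge h^{-1/2}/4$ in a fixed direction. So $|y|\le L$ holds for at most a time $Ch^{1/2}L$ in this block. There are at most $Ch^{14+1/2}$ blocks.
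\end{proof}

We combine this lemma with Corollary \ref{process}. If $h^{13}\le K\le h^{14}$, then
\begin{equation}\label{mom}
\one(|p|>3K)U_a(t,s)\one(|p|\le K)\ \text{is negligible for }0\le t-s\le h^M .
\end{equation}
If $t-s$ is not a multiple of $\Delta$, switch the potentials off after time $t$ to see this. Averaging the corollary over $s\in[0,\Delta)$, we also obtain
\begin{equation}\label{soj}
\int_0^{h^M}\|\one_{\Sigma(h,L)}W^{(h)}u(t)\|^2dt\le Ch^{15}L .
\end{equation}

\section{Proof of Theorem \ref{th3}}

In this section $k=4^Nh^{13}$, and a path is a $k$-path with times in $\Delta\Z$. Put $R_1=0$, $L_1=h^{50N}$, $\nu_1=\eta$, and for $2\le m\le N$,
\begin{gather*}
S_m=hL_{m-1},\qquad R_m=hS_m,\qquad\tau_m=R_m^{1200},\qquad L_m=h^{14}\tau_m,\\
\rho_m=h^{-14}R_m,\qquad\nu_m=h^{-1/(3m)} .
\end{gather*}
Then $\nu_{m-1}/\nu_m\to0$ and $\nu_N\to0$ as $h\to\infty$. The grids $\rho_m\Z$ are nested, and a diameter changes by at most $R_m$ in time $\rho_m$.

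\subsection{Bursts}

\begin{definition}
We define three notions by induction on $m=|D|\ge2$.
\begin{enumerate}
\item A path of $D$ on $[s,t]$ is \emph{expanding} if $\diam D\le2S_m$ at time $s$, if $\diam D>S_m$ throughout, and if no proper subset of $D$ bursts along it.
\item $E_D$ is the set of end points $z(t)$ of expanding paths on intervals $[s,t]$ such that
\[
t\in\rho_m\Z,\qquad R_m\le\diam D\le2R_m\ \text{at time }t,\qquad t-s\le R_m/\nu_m .
\]
\item Along a path $z$ of a set $D'\supset D$, the set $D$ \emph{bursts} at time $t$ if $t\in\rho_m\Z$, $D$ is $L_m$-isolated within $D'$, and $z(t)|_D\in E_D$.
\end{enumerate}
\end{definition}

The set $E_D$ is invariant under a common translation of the $x_j$, and under a common translation of the $p_j$, because paths are Galilei invariant. It is semialgebraic by the Tarski--Seidenberg theorem, and hence a Borel set. The same applies to the sets built from it below.

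\begin{lemma}\label{hubble}
Consider an expanding path of $D$ starting at time $s$, with $m=|D|$, and put $\delta(t)=S_m/(t-s)+\nu_{m-1}$. There are partitions $a(t)$ of $D$ into clusters of diameter at most $2R_{m-1}$ such that, for $s<t\le t'$,
\begin{gather}
\Phi\Big(\frac{x(t)}{t-s}-p_{a(t)}(t)\Big)\le C\delta(t),\label{H1}\\
\Phi\Big(\frac{x(t')}{t'-s}-\frac{x(t)}{t-s}\Big)\le C\delta(t).\label{H2}
\end{gather}
\end{lemma}

\begin{proof}
Call a single particle \emph{tight} at time $t$ if it is $L_1$-isolated. Call a proper subset $G$ with $n\ge2$ elements tight at time $t$ if there is $t_0\in[s,t]$ such that
\begin{itemize}
\item $\diam G\le S_n$ at time $t_0$;
\item $G$ is $L_n$-isolated on $[t_0,t]$;
\item $\diam G<R_n$ at all times in $\rho_n\Z\cap[t_0,t]$.
\end{itemize}
Such a set has diameter at most $2R_n$ at times $t$ and $t+\Delta$. We prove by induction on $m$ that the lemma holds with all clusters of $a(t)$ tight.

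1) \emph{Construction.} By \emph{merging} we mean the following procedure. As long as some cluster $G$ is not $L_{|G|}$-isolated, join it to a cluster within distance $L_{|G|}$. If initially $\diam G\le2R_{|G|}$ for all clusters, then each new cluster with $n$ elements has diameter at most $4R_{n-1}+L_{n-1}\le S_n$. In particular $D$ itself is never formed, and the new clusters present at the end are tight. We obtain $a(s)$ by merging single particles.

To pass from $a(t-\Delta)$ to $a(t)$, we first \emph{split} every cluster $G$ with $n\ge2$ elements such that $t\in\rho_n\Z$, $G$ is $L_n$-isolated at time $t$, and $\diam G\ge R_n$. Let $t_1$ be the earliest time with $\diam G>S_n$ on $[t_1,t]$. The path of $G$ on $[t_1,t]$ is expanding. Since $G$ does not burst, $t-t_1>R_n/\nu_n$. By the induction hypothesis and \eqref{H1}, $G$ has a partition into tight clusters whose relative velocities are at most $C\nu_n$. We replace $G$ by these clusters. We then apply merging, and obtain a partition $a(t)$ into tight clusters.

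2) \emph{Proof of \eqref{H1}.} Fix a time $t_*>s$. Put $\kappa=C_1(t_*-s)\delta(t_*)$ with $C_1$ large, and
\[
\zeta(t)=x(t)-(t-s)p(t),\qquad\Gamma(t)=\max_{a\ge a(t)}\{\Phi(\zeta_a(t))+\kappa\omega(a)\},\qquad t\le t_* .
\]
By \eqref{free}, the motion during one step increases this maximum by at most $C\eta\Delta$. Merging cannot increase it. Suppose that splitting replaces $a(t-\Delta)$ by $a'$. Within each cluster of $a(t-\Delta)$, the components of $\zeta_{a'}(t)$ differ by at most $\kappa$. By Lemma \ref{graf}, applied to the point $\zeta_{a'}(t)$, the maximum over $a\ge a'$ is attained at some $a\ge a(t-\Delta)$. So splitting does not change it. Hence
\[
\Phi(\zeta_{a(t_*)}(t_*))\le\Gamma(t_*)\le\Gamma(s)+C\eta(t_*-s)\le C\kappa .
\]
This gives \eqref{H1}, because $|x^{a(t_*)}|\le CS_m$.

3) \emph{Proof of \eqref{H2}.} Let $t\le r<t'$, and let $a'$ be the finest partition which is coarser than both $a(r)$ and $a(r+\Delta)$. Its clusters have diameter $O(S_m)$ at both times, and $p_{a'}(r+\Delta)=p_{a'}(r)$. Write $\xi(r)=p_{a(r)}(r)$. By \eqref{H1}, each of $\xi(r)$ and $\xi(r+\Delta)$ varies by at most $\kappa'=C\delta(t)$ within the clusters of $a'$.

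By Lemma \ref{graf}, the maximizers of $\Phi(\xi_a)+\kappa'\omega(a)$ for these two vectors all satisfy $a\ge a'$. For such $a$ we have $\xi_a(r)=\xi_a(r+\Delta)$. So the maximizers are the same. It follows that a single partition $a$ is a maximizer on all of $[t,t']$, with $\xi_a$ constant and $|\xi-\xi_a|\le C\kappa'$. Thus $|\xi(t')-\xi(t)|\le C\delta(t)$, and \eqref{H2} follows from \eqref{H1}.
\end{proof}

At every point of $E_D$ there are a decomposition $D=D_1\cup D_2$ and a unit vector $e$ such that
\begin{equation}\label{cut}
e\cdot(x_j-x_l)\ge R_m/N,\qquad j\in D_1,\ l\in D_2 .
\end{equation}
To see this, project the particles onto a diameter and cut at the largest gap.

\begin{lemma}\label{perm}
Let $z\in E_D$ satisfy \eqref{cut}. Then $|v|\ge\nu_m/(2N)$ at $z$. Consider a path of $D$ which starts from $z$ at a time $s\in\rho_m\Z$ and along which no proper subset of $D$ bursts. Along it,
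\[
\operatorname{dist}(D_1,D_2)\ge(R_m+\nu_m(t-s))/(2N).
\]
\end{lemma}

\begin{proof}
Since the grids are nested, $z$ ends an expanding path on $[s-\theta,s]$ with $\theta\le R_m/\nu_m$. For this path $\delta(s)=o(R_m/\theta)$. Every cluster of $a(s)$ lies in $D_1$ or $D_2$, so \eqref{H1} gives $e\cdot v\ge R_m/(2N\theta)$. Join the two paths. As long as the result is expanding, \eqref{H2} gives
\[
e\cdot(x_j-x_l)(t)\ge(t-s+\theta)R_m/(2N\theta),\qquad j\in D_1,\ l\in D_2 .
\]
This bound keeps $\diam D>S_m$ at the next step. Hence it holds throughout.
\end{proof}

\subsection{Separated fragments}

Fix $D_1,D_2$. For parameters $R,\nu$ with $R\nu\ge h$, set
\[
\Theta_s(t)=\bar\chi(v/\nu)\,\chi\big((y-(t-s)v)/R\big).
\]
This operator selects states in which the centers of $D_1$ and $D_2$, traced back freely to time $s$, were within $O(R)$ of each other. It satisfies $\Theta_s(t')U_b(t',t)=U_b(t',t)\Theta_s(t)$.

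If $|s-s'|\ge CR/\nu$, then $\Theta_s(t)\Theta_{s'}(t)^*$ is negligible. Indeed, a factor $\bar\chi(2v/\nu)$ may be inserted between the two factors $\chi$ with negligible error. By nonstationary phase, a free wave with $|v|\ge\nu$ leaves $|y|\le4R$ in that time. Schur's test now gives
\begin{equation}\label{bessel}
\sum_{s\in\rho\Z\cap[0,h^M]}\|\Theta_s(t)\ph\|^2\le C\Big(1+\frac R{\nu\rho}\Big)\|\ph\|^2,\qquad\rho\ge1 .
\end{equation}
Unless stated otherwise, $\nu=h^{-1/4}$ in $\Theta_s(t)$.

The operator $\Theta_s(t)$ is a superposition of Weyl translations along $Y\times Y$. The transform $W$ intertwines these with translations of $X\times X$, multiplied by phases, which obey the same Weyl relations. We thus have $W\Theta_s(t)=\hat\Theta_s(t)W$, where $\hat\Theta_s(t)$ also satisfies \eqref{bessel} by the Stone--von Neumann theorem. Up to a negligible error, $\hat\Theta_s(t)$ moves points only along $Y\times Y$, and by at most
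\begin{equation}\label{move}
h(1+|t-s|/R)\ \text{in }x,\qquad h/R\ \text{in }p .
\end{equation}

We use the Weyl calculus for constant metrics \cite[\S\S18.5--18.6]{Ho}. If a symbol satisfies $|\partial_x^\alpha\partial_p^\beta\gamma|\le C_{\alpha\beta}Al_1^{-|\alpha|}l_2^{-|\beta|}$ with $l_1l_2\ge h$, then $\|\Op(\gamma)\|\le CA$. Products of two such operators with disjoint supports are negligible. We call $(l_1,l_2)$ the scales of $\gamma$.

\begin{lemma}\label{exit}
Let $\psi\in\Ns$, $R=R_m$, $\tau=\tau_m$ and $\rho=\rho_m$. Let $Z_*$ be the set of $(x,p)$ with $|p|\le k$ at which the clusters of $b$ are $\tau/h$-isolated. Then
\[
\sum_{s\in\rho\Z\cap[0,h^M]}\|\one_{Z_*}W\Theta_s(s+\tau)u(s+\tau)\|^2\le R^{-1}.
\]
\end{lemma}

\begin{proof}
1) Let $\sum_s\|F_s\|^2=1$ and put
\[
\ph_s(t)=\Theta_s(t)^*U_b(t,s+\tau)W^*\one_{Z_*}F_s,\qquad t\ge s+\tau .
\]
By duality it suffices to prove $\sum_s|\la\ph_s(s+\tau),u(s+\tau)\ra|\le CR^{-1}$.

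The function $\ph_s$ evolves by $U_b$, and $U_b(s,t)\ph_s(t)$ is supported in $|y|\le4R$. By \eqref{mom} and the free propagation in $y$, for polynomially bounded times $\ph_s(t)$ is negligible outside each of the regions
\begin{equation}\label{micro}
|p|\le4k,\qquad|v|\ge2h^{-1/4},\qquad|y|\le Ck(t-s).
\end{equation}
Its $H^2$-norm is polynomially bounded in $h$, by Duhamel's formula. So the errors made by smooth cut-offs to \eqref{micro} are also negligible in $H^1$.

2) Let $w=R^{400}$, so that $\tau=w^3$. Take the indicator of the set of $x$ for which all maximizers of $|x_a|^2+(3w)^2\omega(a)$ satisfy $a\le b$. Let $q$ be its mollification at radius $w/2$. Then $\partial^\alpha q=O(w^{-|\alpha|})$. Let $r_b(x)$ be the least distance between particles in different clusters of $b$. By Lemma \ref{graf}, $q=0$ for $r_b\le2w$, and $q=1$ for $r_b\ge C_1w$ with $C_1$ large.

Given $x$, let $a'$ and $a''$ consist of the components of the graphs $|x_j-x_l|\le w$ and $|x_j-x_l|\le C_1w$. In the ball of radius $w$ about $x$, all maximizers lie between $a'$ and $a''$. They therefore depend only on the projection $x_{a'}-x_{a''}$. Hence
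\begin{equation}\label{flat}
|(p,\nabla q(x))|\le Cw^{-1}|p_{a'}-p_{a''}| .
\end{equation}

The function $I_bq$ is negligible, and $i[H_0,q]=\Op((p,\nabla q))$. Thus, up to a negligible error,
\begin{equation}\label{ddt}
\frac d{dt}\la q\ph_s(t),u(t)\ra=\la\Op((p,\nabla q))\ph_s(t),u(t)\ra .
\end{equation}
By \eqref{move}, $(1-q)\ph_s(s+\tau)$ is negligible. At $t=s+h^{M'}$, Lemma \ref{disp} and \eqref{cook} give $|\la q\ph_s,u\ra|\le C(Rw)^{3/2}h^{-M'/2}$. The sum of these terms over $s$ is at most $R^{-1}$ if $M'$ is large. It remains to estimate the contribution of \eqref{ddt} from the $O(\log h)$ dyadic ranges $\theta\le t-s\le2\theta$, $\tau\le\theta\le h^{M'}$.

3) Fix $\theta$. By \eqref{micro} we may replace $(p,\nabla q)$ in \eqref{ddt} by
\[
\gamma=(p,\nabla q)\,\chi(p/2k)\,\bar\chi(4h^{1/4}v)\,\chi(y/h^{14}\theta).
\]
Put $\ep=R^{-3}$. We claim that, over any interval $[0,h^{M''}]$,
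\begin{equation}\label{dual}
\int\|\Op(\gamma)u(t)\|^2dt\le Ch^{29}(\ep/w)^2\theta .
\end{equation}
Write $\gamma=\gamma_1+\gamma_2$, with $\gamma_1=\gamma\chi(w(p,\nabla q)/\ep)$. Both symbols have scales $(\ep w/k,\ep)$.

We have $\|\Op(\gamma_1)\|\le C\ep/w$. On the support of $\gamma_1$, the sets $D_1,D_2$ are $w$-isolated and $|v|\ge h^{-1/4}/2$. So $\Sigma(h,5h^{14}\theta)$ contains a neighborhood of this support of size $cw$ in $x$ and $ch^{-1/4}$ in $p$. These sizes exceed the widths of the window, and the dual scales of the symbol, by a power of $h$. Thus $\Op(\gamma_1)W^*$ is negligible on functions supported outside $\Sigma(h,5h^{14}\theta)$. Now \eqref{soj} gives \eqref{dual} for $\gamma_1$.

On the support of $\gamma_2$, \eqref{flat} provides two $w$-isolated clusters within distance $Cw$ whose relative velocity is at least $c\ep$. We use \eqref{soj} with the parameter $h'=R^9$ in place of $h$. Since $h'^{40}=R^{360}\ll w$ and $h'^{-1/2}\ll\ep$, the same argument applies with $\Sigma(h',Cw)$ and $W^{(h')}$. It gives
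\[
\int\|\Op(\gamma_2)u(t)\|^2dt\le C(k/w)^2R^{135}w\le(\ep/w)^2\theta ,
\]
because $\theta\ge w^3$. This proves \eqref{dual}.

4) Choose a smooth $q_1$ with $\partial^\alpha q_1=O(w^{-|\alpha|})$, such that $q_1=1$ for $r_b\le2C_1w$ and $q_1=0$ for $r_b\ge3C_1w$. Then $(1-q_1)\Op(\gamma)$ is negligible. By Lemma \ref{disp}, since $d\ge3$ and $Rw\le\theta$,
\[
\|q_1\ph_s(t)\|\le C(Rw/\theta)^{3/2}\|F_s\| .
\]
Let $\tilde\Theta_s(t)$ be $\Theta_s(t)$ with the parameters $\tilde R=h\theta/w$ and $\tilde\nu=h^{-1/4}/4$. Its two factors, and $q_1$, have scales $(w,h/w)$. Therefore $(1-\tilde\Theta_s(t)^*)q_1\ph_s(t)$ is negligible. So the right side of \eqref{ddt} may be replaced by
\[
\la q_1\ph_s(t),\tilde\Theta_s(t)\Op(\gamma)u(t)\ra .
\]
The constant in \eqref{bessel} for $\tilde\Theta$ is at most $C\theta/w$. By Schwarz's inequality in $(s,t)$ and \eqref{dual}, the dyadic range contributes at most
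\[
C\theta^{1/2}\Big(\frac{Rw}\theta\Big)^{3/2}\Big(\frac\theta w\Big)^{1/2}h^{15}\frac\ep w\,\theta^{1/2}=Ch^{15}R^{-3/2}.
\]
Since $R\ge h^{50}$, the sum over the dyadic ranges is at most $R^{-1}$.
\end{proof}

\subsection{Completion of the proof}

Put $K_m=3^{N-m}h^{13}$. For $|D|=m\ge2$, let $B_D$ be the set of $z=(x,p)\in X\times X$ such that $|p|\le K_m$, $D$ is $L_m$-isolated, and $z|_D\in E_D$.

\begin{lemma}\label{noburst}
If $\psi\in\Ns$ and $|D|=m$, then for every $M$,
\[
\sum_{s\in\rho_m\Z\cap[0,h^M]}\mu_s(B_D)\le h^{15m-50N}.
\]
\end{lemma}

\begin{proof}
We use induction on $m$. Fix a decomposition $D=D_1\cup D_2$, and let $Z$ be the part of $B_D$ where \eqref{cut} holds for some $e$. Take $R=R_m$ in $\Theta_s(t)$, and write $\tau=\tau_m$.

Fix $s\in\rho_m\Z$. For $s\le t\le s+\tau$ define sets $Z_t$ by
\[
Z_s=Z,\qquad Z_{t+\Delta}=\Rg(Z_t\setminus A_t).
\]
Here $A_t=\bigcup_GA_{t,G}$, and $A_{t,G}$ is the part of $Z_t$ where the proper subset $G$ of $D$ bursts within $D$ at time $t$. For $m=2$ the sets $A_t$ are empty. On $Z_t$ we have $|p|\le2K_m$, by Lemma \ref{chain} (1). The set $D$ is $L_m/2$-isolated there, because $k\tau\ll L_m$. By Lemma \ref{perm}, allowing for one more step,
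\begin{equation}\label{sep}
\operatorname{dist}(D_1,D_2)\ge(R_m+\nu_m(t-s))/(3N)\quad\text{on }Z_t .
\end{equation}
In particular $Z_{s+\tau}\subset Z_*$. Note that the displacement of $x$ in \eqref{move} is much smaller than the right side of \eqref{sep}.

Let $\tilde\mu_t=|W\Theta_s(t)u(t)|^2dxdp$. On $Z$ we have $|y|\le2R$ and $|v|\ge\nu_m/(2N)\gg h^{-1/4}$. So $\tilde\mu_s(Z)-\mu_s(Z)$ is negligible. Next, \eqref{move}, \eqref{sep} and the adjoint of Lemma \ref{step} (2) show that, up to a negligible error,
\begin{align*}
\one_{Z_t}W\Theta_s(t)u(t)&=\one_{Z_t}W\Theta_s(t)U_b(t,t+\Delta)u(t+\Delta)\\
&=\one_{Z_t}WU_b(t,t+\Delta)\Theta_s(t+\Delta)u(t+\Delta).
\end{align*}
Lemma \ref{step} (1) now gives $\tilde\mu_t(Z_t\setminus A_t)\le\tilde\mu_{t+\Delta}(Z_{t+\Delta})+O(h^{-\infty})$. Summing over the steps, we obtain
\begin{equation}\label{tele}
\mu_s(Z)\le\tilde\mu_{s+\tau}(Z_*)+\sum_G\sum_{t\in\rho_{|G|}\Z\cap[s,s+\tau]}\tilde\mu_t(A_{t,G})+O(h^{-\infty}).
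\end{equation}

Consider a point of $A_{t,G}$. There $\diam G\le2R_{m-1}$, so $G$ lies in $D_1$ or in $D_2$. A translation along $Y\times Y$ acts on each $D_i$ by a common translation of positions and of velocities. It therefore preserves the condition $z|_G\in E_G$ and the isolation of $G$ within that $D_i$. If its size is at most \eqref{move}, then $G$ stays $L_{|G|}$-isolated from all other particles as well, and $|p|\le2K_m+1\le K_{|G|}$. So the translated point is in $B_G$. Hence
\[
\tilde\mu_t(A_{t,G})\le\|\hat\Theta_s(t)\one_{B_G}Wu(t)\|^2+O(h^{-\infty}).
\]
For fixed $t$, the sum of the main terms over $s$ is at most $Ch^{14+1/4}\mu_t(B_G)$, by \eqref{bessel}.

We now sum \eqref{tele} over $s$. Lemma \ref{exit} and the induction hypothesis, with a larger $M$, give
\[
\sum_s\mu_s(Z)\le2R_m^{-1}+Ch^{14+1/4}h^{15(m-1)-50N}.
\]
Since $R_m\ge h^{50N}$, summation over the decompositions of $D$ finishes the proof.
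\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $T=R_N^2$, and take the random sequence of Corollary \ref{process} on $[0,T]$. With probability tending to one as $h\to\infty$, it is a chain, its initial diameter is at most $S_N$, and $|p(0)|\le h^{13}$. By Lemma \ref{chain} (1) it is then a path.

With probability tending to one we also have $|p(t)|\le K_N=h^{13}$ at all its times, after a harmless change of constants which we now make. The proof of Lemma \ref{noburst} uses only that $K_m\ge h^{13}$, $2K_m+1\le K_{m-1}$ and $2K_m\le k$. These inequalities remain true when all $K_m$ are doubled. So that lemma holds with $K_N=2h^{13}$ as well, and for this value the bound $|p(t)|\le K_N$ follows from Lemma \ref{chain} (1). We conclude that, with probability tending to one, no set bursts on $[0,T]$, not even the set of all particles.

Consider such a path, and suppose that its diameter at time $T$ exceeds $R_N$. Let $s$ be the earliest time such that the diameter exceeds $S_N$ on $[s,T]$. The path is expanding on $[s,T]$. Let $t$ be the first time in $\rho_N\Z\cap[s,T]$ at which the diameter is at least $R_N$. It is then at most $2R_N$. Since there is no burst, $t-s>R_N/\nu_N$. By \eqref{H2} with $t'=T$,
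\[
|x(T)|\le C\nu_NT .
\]
The same bound is trivial if the diameter at time $T$ is at most $R_N$. Thus $\mu_T(|x|>C\nu_NT)\to0$. Since $\nu_N\to0$ and $\sigma/T\to0$, we obtain \eqref{slow} along the sequence $T=T(h)$.
\end{proof}

\end{document}
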